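\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{con}[subsection]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\git}{/\!\!/}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[Positive quaternionic K\"ahler orbifolds and symmetry rank]
{Positive quaternionic K\"ahler orbifolds and symmetry rank: an ADE classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to finite coverings, the compact self-dual Einstein $4$-orbifolds of positive scalar curvature which have a nonzero Killing field. They are quotients of quaternionic projective spaces attached to Dynkin diagrams of type $ADE$. The same description holds in dimension $4m$ when the symmetry rank is at least $m$. We deduce the classification of compact simply connected $3$-Sasakian $7$-manifolds with infinite automorphism group.
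\end{abstract}
\maketitle

\section{Introduction}

A \emph{positive quaternionic K\"ahler orbifold} is a compact connected Riemannian $4m$-orbifold $M$ with positive scalar curvature and holonomy in $Sp(m)Sp(1)$. For $m=1$ one asks that $M$ be self-dual and Einstein. Its \emph{symmetry rank} is the rank of its isometry group.

The smooth examples with $m=1$ are $S^4$ and $\C P^2$ \cite{Hi1} \cite{FK}, and LeBrun and Salamon \cite{LS} conjectured that all smooth examples are symmetric. This was proved for rank $m+1$ by Bielawski \cite{Bi}, for rank at least $\frac m2+3$ by Fang \cite{Fa}, and under a weaker bound in \cite{ORSW}. Proofs of the full conjecture have now appeared in the preprints \cite{Op} \cite{HLW}. We do not use them.

Orbifolds are far more plentiful \cite{GL}. They are needed even for questions about manifolds, since the quotient of a $3$-Sasakian manifold by $Sp(1)$ is in general only an orbifold \cite{BGMR} \cite{BG}. Here the classification results concern the maximal rank $m+1$, where the field equations are linear. Bielawski \cite{Bi} treated toric $3$-Sasakian manifolds. Calderbank and Singer \cite{CS} proved that a positive self-dual Einstein orbifold with \emph{two} commuting Killing fields is, up to a covering, a torus quotient of some $\HH P^n$. With \emph{one} Killing field the equation is the nonlinear $SU(\infty)$ Toda equation \cite{To}. Compact examples were found by Galicki and Nitta \cite{GN}, by Boyer, Galicki and Piccinni \cite{BGP}, and, through the Painlev\'e VI equation, by Hitchin \cite{Hi2}. In this paper we find all of them.

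Let $\Gamma\subset SU(2)$ be a finite group. Let $\Delta$ be its Dynkin diagram, which is empty if $\Gamma=1$, and let $P$ be the weight lattice. Kronheimer \cite{Kr} obtained $\C^2/\Gamma$ as the hyperk\"ahler quotient of $V=\HH^{|\Gamma|}$ by a compact connected group $G$ with character group $P$. Given a surjective homomorphism
$$\phi:G\times U(1)^l\to T^m,$$
let $M(\Gamma,\phi)$ be the quaternionic K\"ahler quotient of the projective space of $V\oplus\HH^l$ by $\ker\phi$. We allow infinite stabilizers, so the metric is at first defined only on a dense open set. When $l=m=1$ and $\phi(g,s)=\zeta(g)s^k$ we write $M(\Gamma,\zeta,k)$. Quotients of this last form go back to \cite{GN}.

\begin{thm}\label{main}
Let $\zeta\in P$ be dominant and let $k\ge0$ be an integer, with $(\zeta,k)\neq0$. Then $M(\Gamma,\zeta,k)$ is a compact self-dual Einstein orbifold with positive scalar curvature and a nonzero Killing field. Conversely, every such orbifold has a quotient by a finite cyclic group which is homothetic to some $M(\Gamma,\zeta,k)$.
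\end{thm}

In particular Hitchin's metrics arise, up to finite coverings, by reduction from $\HH P^n$. The converse part extends to all dimensions.

\begin{thm}\label{rank}
Let a torus $T$ of dimension $m$ act effectively and isometrically on a positive quaternionic K\"ahler orbifold $M^{4m}$. Then there is a finite subgroup $F\subset T$ such that $M/F$ is homothetic to some $M(\Gamma,\phi)$.
\end{thm}

For $M=G_2/SO(4)$, a presentation of $M/\Z_3$ as a quotient of $\HH P^6$ was found by Kobak and Swann \cite{KS}.

For $m=1$ we can also remove the ambiguity of coverings. Automorphisms of a $3$-Sasakian orbifold are understood to preserve all three Reeb fields. Each vertex $i\in\Delta$ determines a conjugacy class $\gamma_i\subset\Gamma$, that of a meridian of the corresponding exceptional curve in the minimal resolution of $\C^2/\Gamma$. For $J\subset\Delta$ let $\Lambda_J$ be the quotient of $P$ by the simple roots $\alpha_j$, $j\in J$. We identify $\Lambda_J\otimes\Q$ with the orthogonal complement of these roots.

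\begin{thm}\label{sas}
Compact $3$-Sasakian $7$-orbifolds $S$ with $\pi_1^{orb}(S)=1$ and an effective action of $U(1)$ by automorphisms correspond bijectively, up to equivariant isomorphism, to quadruples $(\Delta,J,\lambda,k)$, taken up to diagram automorphisms, such that

\noindent (i) $J\subset\Delta$, and the classes $\gamma_i$, $i\notin J$, generate $\Gamma$;

\noindent (ii) $(\lambda,k)\in\Lambda_J\oplus\Z$ is primitive, $k\ge0$, and $\langle\lambda,\alpha_i\rangle>0$ for $i\notin J$.

The orbifold $S$ is a manifold if and only if $k\le1$, every component of $J$ has some type $A_{p-1}$, and $\lambda$ generates the quotient $\Z_p$ of the weight lattice of that component by its root lattice. Finally, $b_2(S)=|\Delta-J|$ if $k>0$, and $b_2(S)=|\Delta-J|-1$ if $k=0$.
\end{thm}

\begin{cor}\label{spheres}
The compact simply connected $3$-Sasakian $7$-manifolds with $b_2=0$ and infinite automorphism group are the round sphere, one manifold for each $(\Delta,J)=(D_n,A_{n-1})$ with $n\ge5$ odd, and six exceptional manifolds:
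\begin{gather*}
(E_6,A_4+A_1),\quad (E_7,A_6),\quad (E_7,A_4+A_2),\\
(E_8,A_7),\quad (E_8,A_6+A_1),\quad (E_8,A_4+A_3).
\end{gather*}
No two are isomorphic, and only the round sphere is an integral homology sphere.
\end{cor}

The $2$-connected manifolds $P_k$ of \cite{GWZ}, which lie over Hitchin's orbifolds, therefore occur in this list.

The proof of Theorem \ref{rank} does not solve the field equations. We regard the hyperk\"ahler cone $X$ of $M$ as an affine variety. The moment map exhibits $X\git T_\C$ as a deformation of some $\C^2/\Gamma$. The Duistermaat--Heckman formula then determines the weight spaces of $\cO(X)$ from the periods of this deformation, apart from explicit factors coming from fixed point sets of real codimension $4$. This identifies the variety $X$ up to a finite quotient, and uniqueness of K\"ahler--Einstein metrics identifies the metric. Reduction of the cone at a nonzero level is the idea of Haydys' correspondence \cite{Ha}. Describing a torus action by its weight spaces follows Altmann and Hausen \cite{AH}, and Namikawa \cite{Na2} has used the moment map in a related way to recognize toric hyperk\"ahler varieties.

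We obtain no classification when the isometry group is finite. In particular the following is proved here only in the presence of a circle action.

\begin{con}
A $3$-Sasakian manifold homotopy equivalent to $S^7$ is the round sphere.
\end{con}

\section{Preliminaries}

We first recall some facts from \cite{Sw} and \cite{BG}. All orbifolds are effective. Let $S$ be a compact $3$-Sasakian orbifold of dimension $4m+3$, and let $X$ be its metric cone, with vertex $0$. Then $X-0$ is a hyperk\"ahler orbifold with an action of $\HH^*$, and $(X-0)/\HH^*$ is a positive quaternionic K\"ahler orbifold. Every such orbifold $M$ arises in this way from its Konishi bundle, and a torus of isometries of $M$ lifts to a torus of automorphisms of that bundle.

For the complex structure $I$, the cone $X$ is a normal affine variety with rational singularities. Its ring $R$ is positively graded by $\C^*\subset\HH^*$, and the holomorphic symplectic form $\omega$ has weight $2$. The local groups contain no complex reflections. So the variety determines the orbifold structure, and $\pi_1^{orb}(S)=\pi_1(X^{reg})$. This group is finite by Myers' theorem.

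A torus $T\subset\Aut(S)$ has a homogeneous moment map $(\mu_\R,\mu)$, where $\mu:X\to\ft_\C^*$ is algebraic. An orbit of $T_\C$ is closed exactly when it meets $\mu_\R^{-1}(0)$, and $X\git T_\C=\mu_\R^{-1}(0)/T$. Write $R=\bigoplus R_\chi$, with $\chi$ in the character lattice $\widehat T$. The element $j\in\HH^*$ acts antiholomorphically and commutes with $T$. The map $f\mapsto\overline{f\circ j}$ therefore shows that
\begin{equation}\label{sym}
R_\chi\text{ and }R_{-\chi}\text{ have the same lowest degree.}
\end{equation}

\begin{thm}[\cite{BBEGZ}, \cite{LT}]\label{KE}
Let $Z$ be a Fano variety with quotient singularities. A weak K\"ahler--Einstein metric on $Z$ with bounded local potentials is a smooth orbifold metric. Any two such metrics differ by an element of $\Aut^0(Z)$.
\end{thm}

We will use this in the following form. Let $X$ be a normal affine cone of dimension $2m+2\ge4$, such that $X-0$ is an orbifold with a holomorphic symplectic form $\omega$ of weight $2$. A \emph{weak cone structure} on $X$ is a hyperk\"ahler structure $(I,J,K)$ on a dense $\C^*$-invariant Zariski open set, where $I$ is the given complex structure, with two properties:

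\noindent (a) the K\"ahler form of $I$ has a potential $\rho$ which extends continuously and positively to $X-0$, and $\rho(tx)=|t|^2\rho(x)$;

\noindent (b) its holomorphic symplectic form $\omega'$ has weight $2$, and $\omega'^{\,m+1}$ is a constant multiple of $\omega^{m+1}$.

\begin{lem}\label{rigid}
A weak cone structure makes $X$ the cone over a $3$-Sasakian orbifold. Any two weak cone structures differ by a graded automorphism of $X$. If both are invariant under a compact torus $T$, the automorphism can be chosen to commute with $T$.
\end{lem}

\begin{proof}
Put $Z=(X-0)/\C^*$. An element of a local group of $Z$ has eigenvalues $t^2$ and $m$ pairs $(a,t^2/a)$, so it is not a reflection. Thus $Z$ has no branch divisor, and it is Fano because $\omega^{m+1}$ has positive weight. The function $\log\rho$ defines a continuous plurisubharmonic metric on $-K_Z$. By (b) it solves the K\"ahler--Einstein equation on a Zariski open set. It then solves it everywhere, since the Monge--Amp\`ere measure of a bounded potential does not charge proper analytic subsets. By Theorem \ref{KE} the cone metric is an orbifold metric. The form $\omega'$ is holomorphic and bounded, so it extends too.

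Now take two structures. Let $A$ be the identity component of the group of graded automorphisms of $X$. It surjects onto $\Aut^0(Z)$, and by Matsushima's theorem it is the complexification of the stabilizer $A_1$ of $\rho_1$. By Theorem \ref{KE} and the polar decomposition, $\rho_2=\exp(i\xi)^*\rho_1$ for a unique $\xi\in\operatorname{Lie}A_1$. Uniqueness makes $\xi$ invariant under $T$. So we may assume that the two metrics agree.

Then $J_2=UJ_1$, where $U$ is parallel and unitary and $J_1UJ_1^{-1}=U^{-1}$. Being antilinear, $J_1$ preserves each eigenspace of $U$. Hence $C=\frac12\log U$ anticommutes with $J_1$, and $e^CJ_1e^{-C}=J_2$. The field $C(r\partial_r)$ is a $T$-invariant holomorphic Killing field with covariant derivative $C$. Its flow conjugates parallel endomorphisms by $e^{tC}$, so it carries $J_1$ to $J_2$.
\end{proof}

Next we recall Kronheimer's family. Identify $\fh=P\otimes\C$ with the $G$-invariant part of $\mathfrak g_\C^*$, and let $\cV\subset V$ be the preimage of $\fh$ under the complex moment map.

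\begin{thm}[\cite{Kr}, \cite{CaS}, \cite{CB}]\label{kron}
\
\par\noindent (1) The map $B_\Gamma=\cV\git G_\C\to\fh$ has central fibre $\C^2/\Gamma$. The open set $B_\Gamma^*$ of closed free orbits has finite complement in each fibre.

\noindent (2) Let $\theta\in P$ be regular. Then $G_\C$ acts freely on the $\theta$-semistable part of $\cV$. The quotient $\cY_\Gamma^\theta\to\fh$ is a smooth family of symplectic surfaces. It is a projective simultaneous minimal resolution of $B_\Gamma$, and an isomorphism over $B^*_\Gamma$. The quotients for $\theta$ and $\theta'$ agree away from the root hyperplanes which separate $\theta$ from $\theta'$.

\noindent (3) The line bundles $L_\chi$ associated with characters identify $P$ with $H^2(\,\cdot\,,\Z)$ of each fibre. The symplectic form of the fibre over $z$ has class $z$, up to a universal constant. The compact curves in this fibre correspond to the $\theta$-simple roots $\alpha$ of the root system $z^\perp$, and $L_\chi$ has degree $\langle\chi,\alpha\rangle$ on them.

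\noindent (4) The space $\cO(\cV)_\chi$ of semi-invariants is $H^0(\cY_\Gamma^\theta,L_\chi)$.
\end{thm}

To see (4), note that by \cite{CB} the map $\cV\to\fh$ is flat, and its fibres are irreducible complete intersections in which the simple representations are dense. A generic fibre consists of simple representations. So $\cV$ is normal and the unstable locus has codimension at least $2$.

\begin{thm}[\cite{KV}, \cite{Na1}]\label{univ}
Let $\widetilde\cY\to E$ be a smooth $\C^*$-equivariant family of symplectic surfaces over a vector space, projective over an affine cone, with weight $2$ on $E$ and on the relative symplectic form. Suppose that the central fibre is the minimal resolution of $\C^2/\Gamma$ with its standard action. Then the period map $E\to\fh$ is linear, and $\widetilde\cY$ is equivariantly and symplectically isomorphic to the pullback of $\cY^\theta_\Gamma$, for $\theta$ dominant and regular.
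\end{thm}

On such a family, a line bundle of nonnegative degree on the compact curves of the central fibre has no higher cohomology, by relative Kawamata--Viehweg vanishing. It is globally generated on the central fibre, since the singularity is rational. Lifting homogeneous sections shows that it is globally generated everywhere, and trivial if all the degrees vanish. In particular $\operatorname{Pic}\widetilde\cY=P$.

\section{Torus quotients of the hyperk\"ahler cone}

In this section $X$ is the cone over a $3$-Sasakian orbifold $S^{4m+3}$, and $T\subset\Aut(S)$ is a torus of dimension $m$. Dimensions of varieties are complex. Put
$$\varpi:X\to B=X\git T_\C .$$
The moment map descends to $\mu:B\to\ft_\C^*$, with fibres $B_z$. It is nonconstant, so $B$ is not a point. For an integer $n$ write $n^\pm=\max(\pm n,0)$.

\vskip3mm
{\bf a. Local structure}
\vskip3mm

Let $x\ne0$ satisfy $\mu_\R(x)=0$. Let $H$ be the group of all lifts of elements of the stabilizer $T_x$ to a uniformizing chart at $x$. The map $H\to T$ has finite kernel, and the identity component $H^0$ is a central torus, of dimension $d$ say. Apply the slice theorem, and then the equivariant Darboux theorem in a uniformizing chart of the slice (cf. \cite{Ma}). A saturated analytic neighbourhood of the orbit is then identified with one in
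\begin{equation}\label{model}
(T_\C\times\C^{m-d}\times W)/H_\C .
\end{equation}
Here $W$ is a faithful symplectic representation of $H$ of dimension $2d+2$. The components of $\mu$ are the coordinates on $\C^{m-d}$ and the quadratic moment map of $H^0$ on $W$. No constant is added to the latter, because a homogeneous moment map vanishes wherever its vector field does.

We call $\varpi(x)$ \emph{ordinary} if $H=U(1)^d$ and $W=\C^2\oplus T^*\C^d$, with the trivial action on $\C^2$ and the standard action on $T^*\C^d$. The case $d=0$ is included. The ordinary points form a union of orbit type strata, and a smooth open set $B^\circ\subset B$.

\begin{lem}\label{local}
The map $\mu$ is flat on $X-0$ and on $B-0$, and its fibres in $B-0$ are normal surfaces. Each fibre has only finitely many points which are not ordinary. The preimage of $(B-0)-B^\circ$ has codimension at least $2$ in $X$.
\end{lem}

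\begin{proof}
Choose Darboux coordinates $u_0,v_0,\dots,u_d,v_d$ on $W$ with $H^0$-weights $\pm\beta_i$. The $\beta_i$ span, so the moment map $\sum u_iv_i\beta_i$ is flat. There is one primitive relation $\sum n_i\beta_i=0$, and we may arrange that all $n_i\ge0$. The $H^0$-invariants are generated by the products $u_iv_i$ together with $f=\prod u_i^{n_i}$ and $g=\prod v_i^{n_i}$, subject to $fg=\prod(u_iv_i)^{n_i}$. The fibres of the moment map on this hypersurface are the normal surfaces
$$fg=\prod(n_is+b_i)^{n_i},\qquad b_i\in\C .$$
The finite group $H/H^0$ preserves each fibre. This proves the first assertion.

The locus $f=g=0$ is finite in each fibre, and its preimage in $W$ has codimension $2$. At a closed orbit outside this locus, the identity component of the stabilizer fixes a plane in the slice. So it remains to consider the case where $W=\C^2\oplus T^*\C^d$ and $H^0$ is the maximal torus of $Sp(d)$. This torus is its own centralizer. Hence $H/H^0$ acts faithfully and symplectically on $\C^2$, and so freely on $\C^2-0$. All closed orbits with nonzero $\C^2$-coordinate are therefore ordinary.
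\end{proof}

\vskip3mm
{\bf b. The family of surfaces}
\vskip3mm

\begin{prop}\label{central}
The map $B\to\ft^*_\C$ is flat with normal fibres, and $B_0\cong\C^2/\Gamma$ as graded varieties, for a finite group $\Gamma\subset SU(2)$.
\end{prop}

\begin{proof}
By Boutot's theorem \cite{Bo}, $B$ has rational singularities, so it is Cohen--Macaulay. By Lemma \ref{local} it has dimension $m+2$ and the fibres are surfaces. Thus the map is flat and $B_0$ is Cohen--Macaulay. Since $B_0$ is normal outside one point, it is normal, and as a cone it is irreducible.

Take $x\ne0$ with $\mu_\R(x)=0$ and $\mu(x)=0$. The orbit map $q\mapsto\varpi(qx)$ is a homogeneous holomorphic map from $\HH^*=\C^2-0$ to $B_0-0$. It extends to a finite, hence surjective, map $\C^2\to B_0$. Its fibres are the cosets of $\Gamma=\{q\in Sp(1):qx\in Tx\}$. Normality gives the result.
\end{proof}

Choose $\theta\in\widehat T$ nontrivial on the identity component of every infinite stabilizer, including $T$ itself. Let $X^\theta\subset X-0$ be the semistable set. All stabilizers in $X^\theta$ are finite, and $\cY=X^\theta/T_\C$ is projective over $B$.

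At an ordinary point, the map $U(1)^d\to T$ is given by linearly independent cocharacters $a_1,\dots,a_d$, not necessarily primitive. We fix their signs by $a_i(\theta)>0$. In \eqref{model} we have $u_iv_i=a_i(\mu)$, and the functions of weight $\chi$ form a free $\cO_B$-module with generator
\begin{equation}\label{gen}
e^\chi\prod u_i^{a_i(\chi)^+}v_i^{a_i(\chi)^-}
=\prod a_i(\mu)^{a_i(\chi)^-}\cdot e^\chi\prod u_i^{a_i(\chi)} ,
\end{equation}
where $e^\chi$ is the character on the factor $T_\C$. So $X^\theta$ is given locally by $\prod u_i\neq0$. It follows that $\cY\to B$ is an isomorphism over $B^\circ$, and that $X^\theta$ is a principal bundle there. Let $\mathcal L_\chi$ be its sheaf of functions of weight $\chi$.

\begin{prop}\label{family}
The family $\cY\to\ft_\C^*$ is analytically locally trivial at every point. Its central fibre $Y$ is a crepant partial resolution of $\C^2/\Gamma$. It has a $\C^*$-equivariant simultaneous minimal resolution $\widetilde\cY$, projective over $B$.
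\end{prop}

\begin{proof}
The local model \eqref{model} applies to $X^\theta$, with $H$ finite. So $\cY$ is locally $\ft^*_\C\times\C^2/H$, with $H\subset SU(2)$. Repeatedly blowing up the singular locus gives $\widetilde\cY$. The map $\cY\to B$ is birational and $B$ is normal, so its fibres are connected. Thus $Y$ is connected and normal, hence irreducible. It is birational to $B_0$ and symplectic, hence crepant.
\end{proof}

\begin{prop}\label{weights}
There are pairwise non-proportional cocharacters $a_1,\dots,a_l$ of $T$, with $a_i(\theta)>0$, such that as algebras
\begin{equation}\label{ring}
R=\bigoplus_{\chi\in\widehat T}\ \prod_{i=1}^l a_i(\mu)^{a_i(\chi)^-}\,H^0(B^\circ,\mathcal L_\chi).
\end{equation}
\end{prop}

\begin{proof}
The preimage in $B$ of a linear hyperplane of $\ft^*_\C$ is a cone, and is normal by Proposition \ref{central}. So it is irreducible and meets $B^\circ$ in a connected set. Hence a cocharacter $a$ which occurs at one ordinary point occurs at every ordinary point with $a(\mu)=0$. Let $a_1,\dots,a_l$ be all those which occur. By \eqref{gen}, the right side of \eqref{ring} is the ring of functions on $\varpi^{-1}(B^\circ)$.

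It remains to show that the complement of this set has codimension at least $2$. By Lemma \ref{local} only $\varpi^{-1}(0)$ needs attention. It lies in $\mu^{-1}(0)$, which has codimension $m$, so we may assume $m=1$. Then every nonzero point of $\varpi^{-1}(0)$ lies in $X^\theta$ or $X^{-\theta}$. A divisor in $\varpi^{-1}(0)$ would thus give a component of $Y$ lying over $0\in B_0$, for one of the two signs. This contradicts Proposition \ref{family}.
\end{proof}

\section{Proof of Theorem 1.2}

We first compute the ring of the model. A homomorphism $\phi:G\times U(1)^l\to T$ amounts to a homomorphism $c:\widehat T\to P$ and cocharacters $a_1,\dots,a_l$ of $T$. It is surjective exactly when $(c,a):\widehat T\to P\oplus\Z^l$ is injective. A factor $\HH$ with $a_i=0$ reduces to a point, and we omit it.

Let $X_\phi$ be the hyperk\"ahler quotient of $V\oplus\HH^l$ by $\ker\phi$ at level zero, so that $M(\Gamma,\phi)=(X_\phi-0)/\HH^*$. By the Kempf--Ness theorem it is the affine quotient of the zero set of the complex moment map. Write $B_c$, $B^*_c$ and $\cY_c^\theta$ for the pullbacks of the spaces of Theorem \ref{kron} by $c:\ft^*_\C\to\fh$, and $z$ for the variable in $\ft_\C^*$.

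\begin{lem}\label{modelring}
We have
$$\cO(X_\phi)=\bigoplus_{\chi\in\widehat T}\ \prod_{i=1}^l a_i(z)^{a_i(\chi)^-}\,H^0(B_c^*,L_{c(\chi)}).$$
\end{lem}

\begin{proof}
The complex moment map equations say that the moment map of $V$ equals $c(z)$ and that $u_iv_i=a_i(z)$, for some $z$. The invariants of $\ker\phi$ are the sum over $\chi$ of the semi-invariants of weight $(c(\chi),a(\chi))$. That summand is
$$\bigl(\cO(\cV)_{c(\chi)}\otimes_{\cO(\fh)}\cO(\ft^*_\C)\bigr)\prod u_i^{a_i(\chi)^+}v_i^{a_i(\chi)^-}.$$
Substituting $v_i=a_i(z)/u_i$ gives the stated factors, so it suffices to identify the tensor product.

Choose a regular $\theta'$ whose closed chamber contains $c(\chi)$. Then $L_{c(\chi)}$ has no higher cohomology on $\cY^{\theta'}_\Gamma$, which is flat over $\fh$. By Theorem \ref{kron}(4) and base change, the tensor product is $H^0(\cY_c^{\theta'},L_{c(\chi)})$.

We claim that every section over $B_c^*$ extends to $\cY^{\theta'}_c$. A divisor in the complement of $B^*_c$ dominates $\ft^*_\C$, and meets a generic fibre in compact curves. For generic $z$, a root orthogonal to $c(z)$ is orthogonal to $c(\chi)$, so $L_{c(\chi)}$ has degree zero on these curves. If the section had zero divisor $D$ and polar divisor $E\ne0$ on a generic fibre, we would get $E^2=D\cdot E\ge0$. This contradicts negative definiteness, and proves the claim. The resulting identifications are restriction maps, so they respect products.
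\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Let $X$ be the cone of $M$, with the notation of Section 3. Choose $N$ which annihilates all stabilizers in $X^\theta$, and let $F$ be the $N$-torsion subgroup of $T$. Replace $X$ and $T$ by $X/F$ and $T/F$. This does not change $B$ or $\cY$, and now $X^\theta\to\cY$ is a principal $T_\C$-bundle. Pull it back to $\widetilde\cY$, and define
$$c:\widehat T\to\operatorname{Pic}\widetilde\cY\to H^2(\widetilde Y,\Z)=P,\qquad c(\chi)=c_1(\mathcal L_\chi),$$
where $\widetilde Y$ is the central fibre.

\emph{The period map is $c$.} The total space of the pulled back bundle resolves the quotient singularities of $X^\theta$. So $\omega$ pulls back to a closed holomorphic form on it, with $\iota_\xi\omega=d\langle\mu,\xi\rangle$. The reduced forms $\omega_z$ on the fibres of $\widetilde\cY$ are symplectic, because the resolutions are crepant. If $\eta$ is a smooth connection form, then $\omega+d\langle\mu,\eta\rangle$ is closed and basic. Its class on the fibre over $z$ is $[\omega_z]+\langle z,[d\eta]\rangle$, which is therefore independent of $z$. It vanishes at $z=0$, since $\omega_0$ has nonzero weight. Thus $[\omega_z]=c(z)$, with the same universal constant as in Theorem \ref{kron}(3).

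\emph{The variety.} By Theorem \ref{univ}, $\widetilde\cY$ is the pullback of Kronheimer's family by $c$. Taking global functions gives $B\cong B_c$, and $\mathcal L_\chi\cong L_{c(\chi)}$ because $\operatorname{Pic}\widetilde\cY=P$. Choose homogeneous isomorphisms of these bundles for a basis of $\widehat T$, and extend them multiplicatively.

Let the $a_i$ be as in Proposition \ref{weights}. If $c(\chi)=0$ and all $a_i(\chi)=0$, then $R_\chi$ contains a unit by \eqref{ring}, so $\chi=0$. Hence $(c,a)$ defines a surjection $\phi$. Both $B^\circ$ and $B^*_c$ have complement of codimension at least $2$. Proposition \ref{weights} and Lemma \ref{modelring} now give a $T$-equivariant isomorphism
$$X\cong X_\phi .$$
It preserves degrees on the invariants, and shifts them on $R_\chi$ by a linear function of $\chi$. Both rings satisfy \eqref{sym}, so this function is zero. The isomorphism is thus graded.

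\emph{The metric.} Consider the open set of $X_\phi$ which lies over $B^*_c$ and on which $\prod a_i(z)\ne0$. It comes from closed free orbits, so it is a smooth hyperk\"ahler manifold. Its potential is induced by the squared norm on $V\oplus\HH^l$. This function is continuous on $X_\phi$, homogeneous, and positive away from $0$.

For both $X$ and $X_\phi$, the top power of the symplectic form is generically a constant times the product of three forms: the invariant volume form of $T_\C$, the form $dz_1\wedge\dots\wedge dz_m$, and $\omega_z$. The isomorphism preserves this product. So the quotient structure is a weak cone structure on $X$. By Lemma \ref{rigid}, $X$ and $X_\phi$ are $T$-equivariantly isomorphic as hyperk\"ahler cones. Dividing by $\HH^*$ proves the theorem.
\end{proof}

The proof applies to the cone over any $3$-Sasakian orbifold $S^{4m+3}$ with an $m$-torus of automorphisms, and to any sufficiently divisible $N$.

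\section{Proof of Theorem 1.1}

From now on $T=U(1)$ and $\theta=1$. We write $X^\pm$ for $X^{\pm\theta}$.

\begin{proof}[Proof of Theorem \ref{main}]
The converse part follows from Section 4. Indeed there is at most one $a_i$, which is a positive integer $k$, and we put $k=0$ if there is none. The weight $\zeta=c(1)$ is dominant because $\mathcal L_1$ is relatively ample on $\cY$.

For the first part, let $X=X_\phi$ be the model attached to $(\Gamma,\zeta,k)$. By Lemma \ref{modelring}, $\cO(X)$ is the ring of functions on
\begin{equation}\label{conic}
U=\{uv=z^k\}\subset L_\zeta^{-1}\oplus L_\zeta\quad\text{over }B_c^* .
\end{equation}
This variety is normal, with at most transversal $A_{k-1}$ singularities. So $X$ is normal, and $U$ is an open subset with complement of codimension at least $2$. It comes from closed orbits with finite stabilizers, so it carries the reduced symplectic form, of weight $2$. We claim that $X-0$ has only quotient singularities.

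Choose $\theta'$ dominant and regular. The bundle $L_\zeta$ on $\cY_c^{\theta'}$ is globally generated. It defines a contraction onto a normal variety $\cY$ over $B_c$, and descends to a relatively ample line bundle there. By the proof of Lemma \ref{modelring}, $X^+$ is the associated principal $\C^*$-bundle over $\cY$.

In the central fibre, the contracted curves are those with $\langle\zeta,\alpha_j\rangle=0$. Their periods vanish on every fibre. Simultaneously resolved deformations of a Du Val point are parametrized by the periods of its exceptional curves, so the induced deformation of each contracted point is trivial. Over $z\neq0$, local triviality follows from the $\C^*$-action. Thus $\cY$ and $X^+$ have quotient singularities, and so does $X^-=j(X^+)$.

Over $z\ne0$ all compact curves are contracted, so $\cY=B_c$ there and $X^+$ contains $\{z\neq0\}$. The points over the punctured central fibre of $B_c$ lie in $U$. The nonzero points over its vertex lie in $X^+\cup X^-$. This proves the claim.

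The symplectic form extends across codimension $2$ in the uniformizing charts, and stays nondegenerate. As in Section 4, the hyperk\"ahler quotient structure is a weak cone structure. Lemma \ref{rigid} shows that $X$ is the cone over a $3$-Sasakian orbifold. The residual circle provides the Killing field.
\end{proof}

\section{Proofs of Theorem 1.3 and Corollary 1.4}

Let $U(1)$ act effectively by automorphisms on a compact $3$-Sasakian $7$-orbifold $S$, not necessarily simply connected. We attach a quadruple to it as follows. Proposition \ref{central} gives $\Delta$. Let $J$ index the curves contracted by $\widetilde Y\to Y$. Then
$$\operatorname{Cl}(\cY)=\operatorname{Cl}(Y)=\Lambda_J .$$
This group is also $\operatorname{Pic}B^\circ$, since stabilizers are finite where $\mu\neq0$, so that $\cY\to B$ is small. By \eqref{model}, $X^+$ is a principal bundle over $\cY^{reg}$. Let $\lambda$ be the class of $\mathcal L_1$. It is ample, so $\langle\lambda,\alpha_i\rangle>0$ for $i\notin J$. Define $k$ as in Section 5.

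By \eqref{gen}, the part of $X$ over $B^\circ$ is $\{uv=\mu^k\}\subset\mathcal L_1^{-1}\oplus\mathcal L_1$. Dividing $S$ by $\Z_n\subset U(1)$ replaces $(\lambda,k)$ by $(n\lambda,nk)$ and leaves $(\Delta,J)$ unchanged.

\begin{lem}\label{pi}
The quotient of $\pi_1^{orb}(S)$ by the class of a principal orbit is $\pi_1(Y^{reg})$. This is the quotient of $\Gamma$ by the subgroup generated by the classes $\gamma_i$, $i\notin J$.
\end{lem}

\begin{proof}
By Proposition \ref{family}, Ehresmann's theorem and the contracting $\C^*$-action, $\cY^{reg}$ is homotopy equivalent to $Y^{reg}$. So the first assertion holds for the $\C^*$-bundle over $\cY^{reg}$. Up to subsets of codimension $2$, we obtain $X^{reg}$ from this bundle by adding the divisor $\{u=0\}$, which is empty if $k=0$. A meridian of this divisor is given by $v=1$, $\mu=e^{it}$, $u=e^{ikt}$. It is homotopic in the bundle to $k$ times the orbit, so the quotient is unchanged. Finally, $Y^{reg}$ is obtained from $(\C^2-0)/\Gamma$ by adding the curves indexed by $\Delta-J$, and this kills their meridians.
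\end{proof}

\begin{proof}[Proof of Theorem \ref{sas}]
Let $\pi_1^{orb}(S)=1$. Lemma \ref{pi} gives (i). Condition (i) implies that $\Lambda_J$ is torsion free, since torsion would give a covering of $Y^{reg}$. Suppose that $(\lambda,k)=n(\lambda',k')$. Using a line bundle of class $\lambda'$, form $\{u'v'=\mu^{k'}\}$ over $B^\circ$. The map $(u',v')\mapsto(u'^n,v'^n)$ is a connected covering of degree $n$, unramified in codimension $1$. So $n=1$, and (ii) holds.

For sufficiently divisible $N$, Section 4 identifies $X/\Z_N$ equivariantly with the model for $(\Gamma,N\lambda,Nk)$, and $X$ is recovered by passing to the universal covering. Every diagram automorphism is induced by the normalizer of $\Gamma$ in $SU(2)$. So the quadruple, up to such automorphisms, determines $S$ and the action.

Conversely, take a quadruple satisfying (i) and (ii). Choose $N$ such that $N\lambda$, viewed in the orthogonal complement of $J$, lies in $P$. By Section 5 the model for $(\Gamma,N\lambda,Nk)$ is the cone over an orbifold $S'$ with quadruple $(\Delta,J,N\lambda,Nk)$. By Lemma \ref{pi}, $\pi_1^{orb}(S')$ is generated by an orbit. So $S'=S/\Z_n$, where $S$ is the universal covering and $\Z_n$ lies in the lifted circle. The vector attached to $S$ is primitive and is a positive multiple of $(\lambda,k)$. It therefore equals $(\lambda,k)$.

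Next we decide when $X-0$ is smooth. It is the union of $X^+$, of $X^-=j(X^+)$, and of the fixed point set. The latter lies over $B_0-0\subset B^\circ$, where $X$ is given by $uv=\mu^k$. This is smooth exactly when $k\le1$. Over a singular point $\C^2/H$ of $Y$, the space $X^+$ is $(\C^*\times\C\times\C^2)/H$, where $H$ acts on $\C^*$ through the local class of $\lambda$. This is smooth exactly when that character is faithful, that is, when $H$ is cyclic and $\lambda$ generates the local class group.

Finally, the Gysin sequence over the Fano variety $Z$ gives $b_2(S)=b_2(Z)-1=\operatorname{rank}\operatorname{Cl}(X)$. If $\lambda\ne0$, the $\C^*$-bundle $\{u\ne0\}$ over $B^\circ$ has class group $\Lambda_J/\Z\lambda$ and only constant units. When $k>0$, the prime divisor $\{u=0\}$ therefore raises the rank by one. If $\lambda=0$, then $J=\Delta$, so $\Gamma=1$, $k=1$ and $X=\C^4$. The formula holds in both cases.
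\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
Choose a circle in $\Aut(S)$. If $k=1$, then $J=\Delta$ and $S$ is the round sphere. Otherwise $k=0$, $\Delta-J$ is a single vertex $i$, and $\lambda$ is the positive generator of $\Lambda_J\cong\Z$. Since $\Lambda_J$ surjects onto each local class group, smoothness means just that all components of $J$ have type $A$.

\emph{Type $A$.} Let $i$ be the $p$-th vertex of $A_{p+q-1}$. Condition (i) says that $p$ and $q$ are coprime. This quadruple belongs to the round sphere in $\HH^2$, with the circle acting with weights $p,q$.

\emph{Types $D$ and $E$.} The vertex $i$ is the branch vertex or one of its neighbours. If the arms have $p-1$, $q-1$ and $r-1$ vertices, then
$$\Gamma=\langle x,y,w: x^p=y^q=w^r=xyw\rangle .$$
The meridians along the first arm are $x,\dots,x^{p-1}$, and that of the branch vertex is the central element $x^p$ \cite{Mu}. So (i) excludes the branch vertex. For its neighbour on the first arm we have $J=A_{q+r-1}+A_{p-2}$. Setting $x^{p-1}=1$ gives $w=y^{-1}$ and $x=y^q=y^{-r}$, so the quotient group is cyclic of order $\gcd(q+r,q(p-1))$. With $q\le r$, this order is $1$ exactly when $(p,q,r)$ is $(2,2,n-2)$ with $n$ odd, or one of
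$$(3,2,3),\ (2,3,4),\ (4,2,3),\ (2,3,5),\ (3,2,5),\ (5,2,3).$$
This is the stated list.

In these cases $\C^2/\Gamma$ has no function of degree $2$, so $\mu$ spans the invariant functions of degree $2$ on $X$. Our circle is thus a maximal torus of $\Aut(S)$. Maximal tori are conjugate, and the types of $\Delta$ and $J$ are those of the singularities of $B_0$ and $B_1$. So the manifolds are pairwise non-isomorphic.

\emph{Homology.} In types $D$ and $E$, let $\zeta$ be the fundamental weight of the vertex $i$. Then $\zeta=N\lambda$, where $N=(q+r)(p-1)$ is the determinant of $J$, and all stabilizers in $S$ have order dividing $N$. Let $e$ be the Euler class on the $6$-orbifold $O=S/U(1)$. We claim that
\begin{equation}\label{cube}
N^3\int_Oe^3=\pm\sigma,\qquad \sigma=\sum_{\alpha>0}\langle\zeta,\alpha\rangle^3 .
\end{equation}

The quotient $\mu_\R^{-1}(t)/U(1)$ is $X^\pm/\C^*$ for $\pm t>0$, and all these quotients agree with $B$ over $B-0$. So $O$ is obtained by gluing the parts of $X^+/\C^*$ and $X^-/\C^*$ over a ball in $B$ along their boundary. Choose regular weights $\theta^\pm$ whose closed chambers contain $\pm\zeta$, both positive on $J$. The two pieces are resolved by the restrictions of $\cY_\Gamma^{\theta^\pm}$ to the line $\C\zeta$, and $Ne$ pulls back to $\pm c_1(L_\zeta)$.

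As in \cite{BKL}, translate this line slightly and generically in $\fh$. This does not change the characteristic number. The new line meets the hyperplanes $\alpha^\perp$ with $\langle\zeta,\alpha\rangle>0$ transversally at distinct points, and misses the others. The two pieces now differ by one Atiyah flop for each such $\alpha$. Each flop contributes $\langle\zeta,\alpha\rangle^3$, with the same sign. This proves \eqref{cube}.

Let $n_s$ be the number of roots with $\langle\zeta,\alpha\rangle=s$. We have:
$$
\begin{array}{l|l|c|c}
(\Delta,J)&n_1,n_2,\dots&\sigma&N\\ \hline
(D_n,A_{n-1})&n(n-1)/2&n(n-1)/2&n\\
(E_6,A_4+A_1)&20,5&60&10\\
(E_7,A_6)&35,7&91&7\\
(E_7,A_4+A_2)&30,15,5&285&15\\
(E_8,A_7)&56,28,8&496&8\\
(E_8,A_6+A_1)&42,35,14,7&1148&14\\
(E_8,A_4+A_3)&40,30,20,10,4&1960&20
\end{array}
$$
In each row some prime $\ell$ divides $\sigma$ but not $N$. With coefficients in $\Z_{(\ell)}$, the Gysin sequence holds for $S\to O$, and $O$ satisfies Poincar\'e duality. If $S$ were an integral homology sphere, $e^3$ would generate $H^6(O;\Z_{(\ell)})$. This contradicts \eqref{cube}.
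\end{proof}

\end{document}
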